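\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\cH}{\mathcal H}
\newcommand{\ov}{\overline}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pf}[1]{\medskip\noindent{\it Proof of #1}: }
\newcommand{\epf}{\hfill$\square$\medskip}

\title{\bf The hull of holomorphy at a non-flat elliptic CR singular point of real codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract}: We solve Bishop's problem at a generic elliptic CR singular point of a real analytic submanifold $M$ of real codimension two in $\C^{n+1}$, $n\ge2$. Earlier solutions require $M$ to be non-minimal at its CR points, which fails for a generic $M$. We prove that the local hull is a wedge with edge $M$. Its two faces are foliated by attached disks, and they are real analytic across $M$, including the singular point. The same method determines the polynomial hulls of all small real analytic perturbations of certain non-flat $2n$-spheres.

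\tableofcontents

\section{Introduction}

Let $M$ be a real submanifold of $\C^{n+1}$. The points near which $\dim T^{(1,0)}M$ is not constant are its CR singular points, and the others are its CR points. In 1965 Bishop [Bis] attached a family of holomorphic disks to an $(n+1)$-dimensional $M$ near an elliptic CR singular point. He asked whether these disks make up the local hull of holomorphy, and how regular this hull is along $M$. The answer, due to Kenig-Webster [KW], Moser-Webster [MW], Huang-Krantz [HK] and Huang [Hu], is that the hull is a Levi-flat manifold with boundary, real analytic up to $M$ when $M$ is real analytic. For two-spheres in $\C^2$ the global problem was treated by Bedford-Gaveau [BG] and Bedford-Klingenberg [BK].

For real codimension two and $n\ge2$, the problem was taken up by Dolbeault-Tomassini-Zaitsev [DTZ1-2]. Local solutions were given by Huang-Yin [HY1-2] and Fang-Huang [FH], and global ones by Lebl-Noell-Ravisankar [LNR] and Fang-Huang-Yin-Zhou [FHYZ]; see also the survey [GS]. These solutions are Levi-flat hypersurfaces, so they require $M$ to be non-minimal at its CR points. This is an overdetermined system of differential equations for $M$. Without it, one can still attach disks by slicing ([Bur], [HY1]), and there are weak solutions of the Levi equation related to hulls (S\l odkowski-Tomassini [ST]). To our knowledge, however, neither the exact shape of the hull nor its regularity has been known for a general $M$. We determine both at a generic elliptic point.

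We use coordinates $(z,w)\in\C^n\times\C$, with $w=u+iv$. Near a CR singular point, placed at the origin, $M$ can be written as
\begin{equation}\label{M}
w=z\mathcal B\ov z^t+2\Re(z\mathcal Az^t)+O(|z|^3),
\end{equation}
where $\mathcal A$ and $\mathcal B$ are $n\times n$ matrices. The slice of $M$ over a line $\C\vec c$ is a surface with Bishop invariant $|\vec c\mathcal A\vec c^{\,t}|/|\vec c\mathcal B\ov{\vec c}^{\,t}|$.

\begin{definition}
(A). A direction $\vec c\ne0$ is elliptic if $2|\vec c\mathcal A\vec c^{\,t}|<|\vec c\mathcal B\ov{\vec c}^{\,t}|$. The singular point is elliptic if every direction is elliptic. (B). The singular point is sectorial if $\vec c\mathcal B\ov{\vec c}^{\,t}\neq0$ for every $\vec c\ne0$.
\end{definition}

Elliptic points are sectorial. At a sectorial point the numerical range of $\mathcal B$ is a convex set missing $0$, so some rotation of $\mathcal B$ has positive definite Hermitian part. Diagonalizing two Hermitian forms simultaneously, we can arrange that
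\begin{equation}\label{angles}
\mathcal B=\operatorname{diag}(e^{i\theta_1},\dots,e^{i\theta_n}),\qquad \theta_1\le\dots\le\theta_n<\theta_1+\pi .
\end{equation}
By [FH, Theorem 1.2], non-minimality forces all the $\theta_j$ to be equal. Our main result concerns the opposite, generic, situation. By the hull of holomorphy of a compact set we mean the intersection of the pseudoconvex open sets containing it. We write $B(r)$ for the ball of radius $r$ about $0$ in $\C^{n+1}$.

\begin{theorem}\label{T1}
Let $M\subset\C^{n+1}$, $n\ge2$, be real analytic and given by (\ref{M}) and (\ref{angles}). Assume that $\theta_1<\theta_2$ and $\theta_{n-1}<\theta_n$, and that the $z_1$-direction and the $z_n$-direction are elliptic. Then there are real analytic real functions $\rho_-,\rho_+$ near $0$, with $d\rho_-\wedge d\rho_+\ne0$ and $M=\{\rho_-=\rho_+=0\}$, such that the wedge
$$W=\{\rho_-\le0,\ \rho_+\le0\}$$
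has the following properties.

(a). For every small $r>0$ there is a $\delta>0$ such that the hull of holomorphy and the polynomial hull of $M\cap\ov{B(r)}$ both coincide with $W$ in $B(\delta)$.

(b). The Levi form of $S_\pm=\{\rho_\pm=0\}$ is positive semi-definite of rank $n-1$ at every point. Near $0$, each leaf of the Levi foliation of $S_\pm$ that meets $W$ does so in a closed holomorphic disk attached to $M$, or in one point of $M$.
\end{theorem}

Nothing is assumed about the terms of order three and higher. The hypotheses hold for an open dense subset of the elliptic quadratic parts. In $\C^3$ they hold at every elliptic point that is not quadratically flattenable, that is, at which $\theta_1\neq\theta_2$. Example 5.2 shows that the ellipticity assumption cannot be dropped. We do not treat points with a multiple extreme angle, nor submanifolds that are only smooth.

The two faces come from the following substitute for holomorphic flattening, which requires no definiteness.

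\begin{theorem}\label{T2}
Let $M$ be real analytic and given by (\ref{M}), and let $\theta\in\R$. Assume that the Hermitian form $\Im(e^{-i\theta}z\mathcal B\ov z^t)$ has a one-dimensional kernel, spanned by an elliptic direction. Then there is exactly one germ at $0$ of a real analytic hypersurface that contains $M$, is tangent at $0$ to $\{\Im(e^{-i\theta}w)=0\}$, and has a degenerate Levi form at every point.
\end{theorem}

For $n=1$ this is the flattening theorem of [MW] and [HK]. The method also gives a global result. Let $\B$ be the unit ball of $\C^n\times\R$, with coordinates $x=(z,u)$.

\begin{theorem}\label{T3}
Let $n\ge2$ and $\lambda_1\le\dots\le\lambda_n$, with $\lambda_1<\lambda_2$, $\lambda_{n-1}<\lambda_n$ and $\lambda_1\le0\le\lambda_n$. Let $U$ be a neighborhood of $\ov\B$ in the complexification $\C^{2n+1}$. There is a $\delta>0$ with the following property. If $h$ is holomorphic on $U$ and real on $\ov\B$, and $\sup_U|h|<\delta$, then the polynomial hull of the sphere
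$$M_h=\Big\{x\in\p\B,\ \ v=\sum\lambda_j|z_j|^2+h(x)\Big\}$$
is $\{x\in\ov\B,\ \varphi_-(x)\le v\le\varphi_+(x)\}$. Here $\varphi_\pm$ are real analytic near $\ov\B$, and $(\varphi_+-\varphi_-)/(1-|x|^2)$ is real analytic and positive. The graphs of $\varphi_\pm$ over $\B$ have Levi rank $n-1$ and are foliated by disks attached to $M_h$.
\end{theorem}

Our strategy is that of Fang-Huang [FH, \S\S6--7], which builds on [HK] and [HY1-2]. One attaches disks along an elliptic direction and compares this analytic family with a formal power series solution. In [FH] the disks lie in parallel slices, and non-minimality makes their union independent of the slicing. Here the union does depend on the slicing, and in general no holomorphic slicing produces a face of the hull (Example 5.1). We select instead the disks that lift holomorphically to the conormal bundle of $M$. These are the defective disks of Tumanov [Tu], in the description of Baouendi-Rothschild-Tr\'epreau [BRT]. Related uses of families of curves for Monge-Amp\`ere equations are due to Lempert [Le], Bedford [Bed] and Donaldson [Do]. The lifting problem has a one-dimensional obstruction, which we show always vanishes. Formal flattening is replaced by a formal Dirichlet problem for the Levi determinant. Because its solution has polynomial coefficients, we never have to study the disks as they shrink to points.

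The paper is arranged as follows. In \S2 we solve the formal problem, and in \S3 we construct the disks. Theorem \ref{T2} is proved in \S4. In \S5 we prove Theorem \ref{T1} and give two examples. Theorem \ref{T3} is proved in \S6.

\section{The Levi determinant: a formal argument}

\subsection{The linearized problem}

Write $z=(z_1,z')$ and $y=(z',u)$, so that $x=(z_1,y)$. For a real function $\psi(x)$, put $\rho=\psi-v$ and
\begin{equation}\label{J}
J(\psi)=\det\begin{pmatrix}0&\rho_{\ov b}\\ \rho_a&\rho_{a\ov b}\end{pmatrix},
\end{equation}
where the subscripts $a,b$ denote derivatives in the variables $z_1,\dots,z_n,w$. The Levi form of the graph $\{v=\psi\}$ is degenerate exactly where $J(\psi)=0$.

A {\it model pair} $(\varphi_0,Q)$ consists of two real polynomials in $x$ of degree at most two, subject to three conditions:
\begin{itemize}
\item $\varphi_0$ depends only on $y$;
\item the part $e(z_1)$ of $Q$ that is quadratic in $(z_1,\ov z_1)$ is positive definite;
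\item the ellipse $E_y=\{z_1:Q(z_1,y)<0\}$ is non-empty for some $y$.
\end{itemize}
For $\psi=\varphi_0$, the $z_1$-row and the $\ov z_1$-column in (\ref{J}) vanish. Let $m(y)$ be the complementary minor. It is a real polynomial of degree at most two. Expanding the determinant gives
\begin{equation}\label{lin}
J(\varphi_0+\chi)=m(y)\,\chi_{1\ov1}+N(\chi).
\end{equation}
Each term of $N(\chi)$ is a polynomial of degree at most two times a product of at least two derivatives of $\chi$, each of order one or two.

We give $z,\ov z$ weight one and $u$ weight two. The next lemma is Fischer's classical argument; compare [KS].

\begin{lemma}\label{fischer}
Let $(\varphi_0,Q)$ be a model pair, and let $a,b$ be real polynomials in $x$. There is a unique real polynomial $\chi$ such that $\chi_{1\ov1}=a$ and $Q$ divides $\chi-b$. Its degree is at most $\max(\deg a+2,\deg b)$. If $Q,a,b$ are weighted homogeneous of weights $2,k-2,k$, then $\chi$ is weighted homogeneous of weight $k$.
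\end{lemma}

\pf{Lemma \ref{fischer}} Put $LP=(QP)_{1\ov1}$. If $LP=0$, then $QP$ is harmonic in $z_1$ and vanishes on $\p E_y$, for an open set of $y$. Hence $P=0$ by the maximum principle. The map $L$ does not raise the degree, and it preserves weights when $Q$ has weight two. So it is bijective on each of the corresponding finite-dimensional spaces. Take $\chi=b+QL^{-1}(a-b_{1\ov1})$. \epf

\subsection{The formal solution}

Let $M$ and $\theta$ be as in Theorem \ref{T2}. The new coordinate $e^{-i\theta}w+2i\sin\theta\,(z\mathcal Az^t)$, which we again call $w$, turns (\ref{M}) into
$$w=e^{-i\theta}z\mathcal B\ov z^t+2\Re(e^{i\theta}z\mathcal Az^t)+O(|z|^3).$$
After a linear change in $z$, and after replacing $\theta$ by $\theta+\pi$ if necessary, $M$ is given by
\begin{equation}\label{norm}
u=g(z)=q(z)+O(|z|^3),\qquad v=h(z)=H(z')+O(|z|^3).
\end{equation}
Here $H=\sum_{j\ge2}\pm|z_j|^2$, and $q$ is a real quadratic form. Ellipticity says that $q(z_1,0)$ is positive definite. Thus $(H,\,q-u)$ is a model pair, with $m=\pm\frac14$.

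\begin{lemma}\label{formal}
There is a unique real formal series $\varphi=H+\sum_{k\ge3}\varphi_k(x)$, with $\varphi_k$ weighted homogeneous of weight $k$, such that $J(\varphi)=0$ and $\varphi(z,g(z))=h(z)$.
\end{lemma}

\pf{Lemma \ref{formal}} For any series of this shape, put
\begin{equation}\label{scale}
\varphi^\e(z,u)=\e^{-2}\varphi(\e z,\e^2u)=H+\sum_{k\ge3}\e^{k-2}\varphi_k .
\end{equation}
Counting powers of $\e$ in (\ref{J}) gives $J(\varphi^\e)(z,u)=J(\varphi)(\e z,\e^2u)$. So the part of weight $k-2$ in $J(\varphi)$ is the coefficient of $\e^{k-2}$ in $J(\varphi^\e)$. By (\ref{lin}), it equals $m(\varphi_k)_{1\ov1}$ plus a polynomial determined by $\varphi_3,\dots,\varphi_{k-1}$. Likewise, the part of degree $k$ in $\varphi(z,g(z))$ is $\varphi_k(z,q(z))$ plus a polynomial determined by $\varphi_3,\dots,\varphi_{k-1}$. Lemma \ref{fischer} now determines the $\varphi_k$ one after another. \epf

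\subsection{Polynomial inequalities}

We recall three standard facts about polynomials $P$ in $x$. They follow from the continuity of the extremal function of a real ball and from the Bernstein-Walsh-Siciak theorem ([Si], [Kl, Chapter 5]).

\medskip
\noindent(B1). If $\omega\subset\R^{2n+1}$ is open and non-empty, and $\Omega\subset\C^{2n+1}$ is bounded, then there is a $\Lambda$ such that $\sup_\Omega|P|\le\Lambda^{\deg P}\sup_\omega|P|$ for all $P$.

\medskip
\noindent(B2). Given $\Lambda>1$, this inequality holds with $\omega=(1-\eta)\B$, for some $\eta>0$ and some complex neighborhood $\Omega$ of $\ov\B$.

\medskip
\noindent(B3). Given a complex neighborhood $U$ of $\ov\B$, there are $R>1$ and $C$ with the following property. Every bounded holomorphic function $h$ on $U$ that is real on $\ov\B$ equals $\sum_{d\geq0} P_d$ on $\ov\B$, where $P_d$ is a real polynomial of degree at most $d$ and $\sum R^d\sup_\B|P_d|\le C\sup_U|h|$.

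\section{Disks with holomorphic conormals: a geometric argument}

In this section we solve the equation $J(\psi)=0$ near one ellipse of positive size.

\begin{proposition}\label{disks}
Let $(\varphi_0,Q)$ be a model pair. Fix $y_0$ with $E_{y_0}\ne\emptyset$ and $m(y_0)\ne0$, and put $\Gamma=\ov{E_{y_0}}\times\{y_0\}$. Let $Q_\e(x)$ and $h_\e(x)$ be real functions depending on a parameter $\e$ in a real Banach space, with $Q_0=Q$ and $h_0=\varphi_0$. Assume that they extend as bounded holomorphic functions of $(x,\e)$ to a complex neighborhood of $\Gamma\times\{0\}$.

Then there are a connected neighborhood $\omega$ of $\Gamma$ and a function $\psi_\e(x)$, real analytic in $(x,\e)$ for $x\in\omega$ and $\e$ small, such that
$$\psi_0=\varphi_0,\qquad J(\psi_\e)=0\ \text{ on }\omega,\qquad\psi_\e=h_\e\ \text{ on }\omega\cap\{Q_\e=0\}.$$
Moreover, $\psi_\e=\varphi_0+\sum_{k\ge1}\Psi_k(\e,\dots,\e)$, where the $\Psi_k$ are symmetric $k$-linear maps satisfying
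\begin{equation}\label{cauchy}
\sup_\omega|\Psi_k(\e_1,\dots,\e_k)|\le C^k\|\e_1\|\cdots\|\e_k\| .
\end{equation}
\end{proposition}

\pf{Proposition \ref{disks}} Put $\rho_\e=h_\e-v$ and $M_\e=\{Q_\e=\rho_\e=0\}$.

\medskip
{\bf Step I. The equations.} For $y$ near $y_0$ we have $Q=e(z_1-a(y))-s(y)^2$, with $a$ real affine and $s>0$. Let $\sigma$ be the Riemann map from the unit disk onto $\{e<1\}$, with $\sigma(0)=0$ and $\sigma'(0)>0$. It extends univalently past the unit circle. On that circle $i\zeta\sigma'$ is tangent to the ellipse and $\zeta\sigma'$ points outward. Hence
$$\kappa(\zeta):=\zeta\sigma'(\zeta)\,Q_{z_1}\big(a(y_0)+s(y_0)\sigma(\zeta),y_0\big)>0\qquad(|\zeta|=1).$$

Fix $b>1$ close to $1$. Let $\cH$ be the Banach algebra of functions continuous on $\{1/b\le|\zeta|\le b\}$ and holomorphic inside, with the supremum norm. Let $\cH_+$ consist of those that extend holomorphically to $|\zeta|<b$, and $\cH_\R$ of those that are real on $|\zeta|=1$. Conjugation and real and imaginary parts are taken on the unit circle; they act boundedly on $\cH$ by reflection. The Laurent decomposition is bounded, so
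\begin{equation}\label{schwarz}
k\mapsto(\Re k,\ \Im k(0))\quad\text{is an isomorphism }\ \cH_+\to\cH_\R\times\R .
\end{equation}
For $b$ close enough to $1$, $\sigma'$ is invertible in $\cH_+$ and $\kappa$ is invertible in $\cH_\R$.

Our unknowns are a disk $f\in\cH_+^{n+1}$, a $(1,0)$-covector $\xi\in\cH_+^{n+1}$, functions $\alpha,\beta\in\cH_\R$, and a number $\mu\in\R$. On the unit circle we require
\begin{equation}\label{sys}
Q_\e(f)=0,\quad\rho_\e(f)=0,\quad \xi+i\mu\zeta^{-1}dz_1=\alpha\,\p Q_\e(f)+\beta\,\p\rho_\e(f).
\end{equation}
We add the normalizations
\begin{equation}\label{normal}
f_1(0)=a(y),\quad\Im f_1'(0)=0,\quad y(f(0))=y,\quad\frac1{2\pi}\int_0^{2\pi}\beta(e^{it})\,dt=1 .
\end{equation}
For $\e=0$, a solution is
\begin{equation}\label{base}
f=\big(a(y)+s(y)\sigma,\ z',\ u+i\varphi_0(y)\big),\quad\xi=\p\rho_0,\quad\alpha=0,\quad\beta=1,\quad\mu=0 .
\end{equation}
Near this solution, (\ref{sys}) and (\ref{normal}) are real analytic equations between real Banach spaces, with parameters $(y,\e)$.

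\medskip
{\bf Step II. The linearization.} We show that the linearization at (\ref{base}), with $y=y_0$, is bijective. A dot denotes a variation, and a star denotes the $(z',w)$-components. We solve three groups of equations in turn, with arbitrary right-hand sides.

(i). Since $\rho_0$ does not depend on $z_1$, the $dz_1$-component of the third equation reads
$$\dot\xi_1+i\dot\mu\zeta^{-1}-\dot\alpha Q_{z_1}=G .$$
Multiplying by $\zeta\sigma'$ gives $k-\kappa\dot\alpha=\zeta\sigma'G$, where $k=\sigma'(\zeta\dot\xi_1+i\dot\mu)$. The pairs $(\dot\xi_1,\dot\mu)$ correspond bijectively to the $k\in\cH_+$ with $\Re k(0)=0$. By (\ref{schwarz}), the imaginary part of the equation determines $k$. The real part then determines $\dot\alpha$.

(ii). Now that $\dot\alpha$ is known, the second equation and the remaining components of the third prescribe
\begin{equation}\label{block}
d\rho_0(\dot f_*)\quad\text{and}\quad\dot\xi_a-\dot\beta\rho_{0,a}-\sum_b\big(\rho_{0,ab}\dot f_b+\rho_{0,a\ov b}\ov{\dot f_b}\big),
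\end{equation}
where $a,b$ run over $(z',w)$. The coefficients are constant. They define a surjective real linear map $\C^{2n}\times\R\to\R\times\C^n$. Its kernel has real dimension $2n$ and is parametrized by $(\dot y,\dot\beta)$. The kernel projects injectively onto a subspace $T$ of the space $\C^{2n}$ of pairs $(\dot f_*,\dot\xi_*)$.

The subspace $T$ is totally real, as observed by Webster [We]. Indeed, suppose that $(V,\eta)$ and $i(V,\eta)$ both lie in $T$, with corresponding values $\beta_1,\beta_2$ of $\dot\beta$. Then
$$\sum_b\rho_{0,\ov b}\ov{V_b}=0,\qquad 2i\sum_b\rho_{0,a\ov b}\ov{V_b}=(\beta_2-i\beta_1)\rho_{0,a}.$$
As $m(y_0)\ne0$, we get $V=0$ and $\beta_1=\beta_2=0$, and hence $\eta=0$.

Choose complex linear coordinates in which $T=\R^{2n}$. Prescribing (\ref{block}) amounts to prescribing the imaginary part of $(\dot f_*,\dot\xi_*)$, after which $\dot\beta$ is determined. By (\ref{schwarz}) there is a solution, unique up to a constant element of the kernel. The last two conditions in (\ref{normal}) fix this constant.

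(iii). The first equation now prescribes $\Re(Q_{z_1}\dot f_1)$. Write $\dot f_1=\dot f_1(0)+\zeta\sigma'k$. The first two conditions in (\ref{normal}) prescribe $\dot f_1(0)$ and $\Im k(0)$. So $\kappa\Re k$ is prescribed, and (\ref{schwarz}) determines $k$.

The implicit function theorem now gives a solution of (\ref{sys}) and (\ref{normal}) that is real analytic in $(y,\e)$ near $(y_0,0)$ and equals (\ref{base}) for $\e=0$.

\medskip
{\bf Step III. The obstruction $\mu$ vanishes.} The real part of the right side of the third equation in (\ref{sys}) annihilates $TM_\e$. On the unit circle $i\zeta f'$ is tangent to $M_\e$. Therefore the function
$$\zeta\,\xi(f')+i\mu f_1'\in\cH_+$$
is real on the circle, and so is a real constant. Its value at $0$ is $i\mu f_1'(0)$, and $f_1'(0)>0$. Thus $\mu=0$ and $\xi(f')\equiv0$.

Next let $\dot f$ be the derivative of $f$ with respect to one of the real coordinates of $y$. It too is tangent to $M_\e$ on the circle. So $\xi(\dot f)\in\cH_+$ has zero real part there, and is an imaginary constant. Hence
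\begin{equation}\label{ann}
\xi(f')=0,\qquad\Re\xi(\dot f)=0\qquad\text{for all }|\zeta|<b .
\end{equation}

\medskip
{\bf Step IV. The hypersurface.} For $\e=0$, the map $(\zeta,y)\mapsto x(f(\zeta))$ is a diffeomorphism from a neighborhood of $\{|\zeta|\le1\}\times\{y_0\}$ onto a neighborhood of $\Gamma$. For small $\e$ it therefore has an inverse on a fixed neighborhood $\omega$ of $\Gamma$, real analytic in $(x,\e)$. So over $\omega$ the disks fill a graph $\{v=\psi_\e(x)\}$, and $\psi_0=\varphi_0$.

The function $Q_\e(f)$ vanishes for $|\zeta|=1$. It is $C^1$-close to $s(y)^2(e(\sigma)-1)$, so it vanishes nowhere else. Since $\rho_\e(f)=0$ for $|\zeta|=1$, we obtain $\psi_\e=h_\e$ on $\omega\cap\{Q_\e=0\}$.

Put $\rho=\psi_\e-v$. The covector $\xi$ is close to $\p\rho_0$, hence non-zero, and by (\ref{ann}) its real part annihilates the tangent spaces of the graph. Thus $\xi_a=\lambda\rho_a(f)$ for all $a$, with $\lambda$ real and non-zero. Applying $\p/\p\ov\zeta$ and using $\xi(f')=0$, we find
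$$\lambda_{\ov\zeta}\,\rho_a+\lambda\sum_b\rho_{a\ov b}\ov{f_b'}=0,\qquad\sum_b\rho_{\ov b}\ov{f_b'}=0 .$$
Since $f_1'\neq0$, the matrix in (\ref{J}) has a non-zero null vector. Hence $J(\psi_\e)=0$.

Finally, $\psi$ extends as a bounded holomorphic function to a complex neighborhood of the compact set $\Gamma\times\{0\}$. After shrinking $\omega$, the Cauchy estimates and polarization give (\ref{cauchy}). \epf

\section{Proof of Theorem \ref{T2}}

We use the coordinates (\ref{norm}). A real analytic hypersurface tangent to $\{v=0\}$ at $0$ is a graph $\{v=\varphi(x)\}$ with $d\varphi(0)=0$. If it contains $M$, the part of weight two in $\varphi$ is $H$. So uniqueness follows from Lemma \ref{formal}. It remains to prove that the series $\varphi$ of that lemma converges.

For $\e\in\R$, put
$$g_\e(z)=\e^{-2}g(\e z),\qquad h_\e(z)=\e^{-2}h(\e z),\qquad Q_\e=g_\e-u .$$
Proposition \ref{disks} applies to the model pair $(H,\,q-u)$ and to $y_0=(0,1)$. It gives $\psi_\e=H+\sum_{k\ge1}\e^k\Psi_k(x)$, with $|\Psi_k|\le C^k$ on $\omega$. We claim that
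\begin{equation}\label{match}
\Psi_k=\varphi_{k+2}\quad\text{on }\omega .
\end{equation}
Assume this for all indices less than $k$, and put $\chi=\Psi_k-\varphi_{k+2}$. As power series in $\e$, both $\psi_\e$ and the series $\varphi^\e$ in (\ref{scale}) satisfy $J=0$. Comparing the coefficients of $\e^k$ by means of (\ref{lin}), we get $\chi_{1\ov1}=0$. Both series become $h_\e$ after the substitution $u=g_\e(z)$. Comparing the coefficients of $\e^k$ again, we get $\chi=0$ on $\omega\cap\{u=q\}$.

For $y$ near $y_0$, the set $\omega$ contains $\ov{E_y}\times\{y\}$, and $\chi$ vanishes there by the maximum principle. Since $\chi$ is real analytic and $\omega$ is connected, (\ref{match}) follows.

Thus $\varphi_k$ is a polynomial of degree at most $k$ with $|\varphi_k|\le C^{k-2}$ on $\omega$. By (B1), $|\varphi_k|\le C_1^k$ on the unit polydisk of $\C^{2n+1}$. By weighted homogeneity, $\sum\varphi_k$ converges uniformly on a complex neighborhood of $0$. This proves Theorem \ref{T2}. \epf

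\section{Proof of Theorem \ref{T1}}

\subsection{The two faces and an upper bound for the hull}

For $\theta=\theta_1$, the Hermitian form in Theorem \ref{T2} is $\sum_j\sin(\theta_j-\theta_1)|z_j|^2$. It is positive semi-definite, and its kernel is the $z_1$-axis. We obtain a hypersurface $S_-$. In the coordinates (\ref{norm}) it is defined by $\rho_-=\varphi-v$, with $H=|z'|^2$. Its Levi form has $n-1$ positive eigenvalues at $0$, hence near $0$, and it is degenerate everywhere. So it is positive semi-definite of rank $n-1$.

Complex conjugation of $\C^{n+1}$ reverses the order of the angles. Thus $\theta=\theta_n$ gives in the same way a hypersurface $S_+=\{\rho_+=0\}$, and every statement proved below for one face also holds for the other. In the original coordinates,
$$\rho_-=-\Im(e^{-i\theta_1}w)+O(2),\qquad\rho_+=\Im(e^{-i\theta_n}w)+O(2).$$
Since $\vartheta:=\theta_n-\theta_1\in(0,\pi)$, the two hypersurfaces are transversal. Hence $S_-\cap S_+=M$ near $0$.

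We write $\widehat K$ for the polynomial hull of a compact set $K$.

\begin{lemma}\label{upper}
Let $\omega\subset\C^n\times\R$ be an open ball, and let $\varphi$ be smooth near $\ov\omega$. Assume that $\varphi-v$ has positive semi-definite Levi form along the graph of $\varphi$. If $K$ is a compact subset of $\{x\in\omega,\ v\ge\varphi(x)\}$, then so is $\widehat K$.
\end{lemma}

\pf{Lemma \ref{upper}} By convexity, $\widehat K$ lies over $\omega$. Suppose that $\tau_0=\max_{\widehat K}(\varphi-v)>0$. The domains $D_\tau=\{x\in\omega,\ v>\varphi-\tau\}$ are pseudoconvex, and they contain $\widehat K$ when $\tau>\tau_0$. By the Oka-Weil theorem, $\widehat K$ then lies in the $\mathcal O(D_\tau)$-convex hull of $K$. The Cartan-Thullen theorem gives
$$\operatorname{dist}(\widehat K,\p D_\tau)=\operatorname{dist}(K,\p D_\tau)\ge\operatorname{dist}(K,\p D_{\tau_0})>0 .$$
But the left side tends to zero as $\tau\downarrow\tau_0$. \epf

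The coordinate changes leading to (\ref{norm}) are polynomial automorphisms, so they preserve polynomial hulls. Put $K=M\cap\ov{B(r)}$, with $r$ small. Applying Lemma \ref{upper} to both faces, we get $\widehat K\subset W$. The hull of holomorphy of $K$ is contained in $\widehat K$. To prove (a), it therefore suffices to find a $\delta>0$ such that every pseudoconvex open set containing $K$ contains $W\cap B(\delta)$.

\subsection{Filling the wedge by disks}

We work in the coordinates (\ref{norm}) adapted to $S_-$. Since its Levi form has constant rank, the null spaces are tangent to a real analytic foliation of $S_-$ by complex curves [Fr]. At $0$ the null space is the $z_1$-axis. So the leaf through $(0,z',u+i\varphi(0,y))$ is a holomorphic graph $z_1\mapsto\gamma(z_1;y)$ over the $z_1$-axis.

Let $\gamma(z_1;y,\tau)$ be the translate of $\gamma(z_1;y)$ by $i\tau$ in the $w$-coordinate. Then $(z_1,y,\tau)$ are real analytic coordinates near $0\in\C^{n+1}$, in which $\rho_-=-\tau$. Put
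$$\phi(z_1;y,\tau)=\rho_+(\gamma(z_1;y,\tau)).$$

On the leaf through $0$ we have $z'=O(z_1^2)$ and $w=O(z_1^2)$. The equation $v=\varphi$ then gives $\Im w=O(|z_1|^3)$, so that $w=O(z_1^3)$. Also $d\rho_+(0)=-\sin\vartheta\,du+\cos\vartheta\,dv$. On $S_-$ both $\rho_+$ and $g-u$ define $M$, so their quotient is real analytic, with value $\sin\vartheta$ at $0$. Therefore
$$\phi(z_1;0,0)=\sin\vartheta\;q(z_1,0)+O(|z_1|^3),\qquad\frac{\p\phi}{\p u}(0)=-\sin\vartheta<0 .$$

Let $V$ be any neighborhood of $0$. Choose successively small numbers $\eta$, $\eta'$ and $\eta''$. Then for $|z_1|\le\eta$, $|u|\le\eta'$, $|z'|\le\eta''$ and $0\le\tau\le\eta''$, the point $\gamma(z_1;y,\tau)$ lies in $V$, and $\phi$ is
\begin{itemize}
\item strictly convex in $z_1$ and strictly decreasing in $u$;
\item positive when $|z_1|=\eta$, and positive when $u=-\eta'$.
\end{itemize}
Let $D(y,\tau)$ be the image under $\gamma(\cdot\,;y,\tau)$ of $\{|z_1|\le\eta,\ \phi\le0\}$. As $u$ increases from $-\eta'$, this set is first empty. If it becomes non-empty, it is first one point and afterwards a continuously varying closed holomorphic disk. We regard a point as its own boundary.

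The sets $D(y,\tau)$ cover a neighborhood of $0$ in $W$, and their boundaries lie in $S_+\cap W\cap V$. The sets $D(y,0)$ cover a neighborhood of $0$ in $S_-\cap W$, and their boundaries lie in $M\cap V$. This proves (b).

Now let $\Omega$ be a pseudoconvex open set containing $K$. Take $V$ inside the original ball $B(r)$, and apply the continuity principle to the families $u\mapsto D(y,0)$. We find that $\Omega$ contains a neighborhood of $0$ in $S_-\cap W$, and this neighborhood is independent of $\Omega$. The same holds for $S_+\cap W$. So $\Omega$ contains $S_+\cap W\cap V'$, for a neighborhood $V'$ of $0$ independent of $\Omega$.

Repeat the construction with $V'$ in place of $V$, and apply the continuity principle to all the families $u\mapsto D(y,\tau)$. We conclude that $\Omega\supset W\cap B(\delta)$, with $\delta$ independent of $\Omega$. This proves (a) and completes the proof of Theorem \ref{T1}. \epf

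\subsection{Two examples}

\noindent{\it Example 5.1}: Let $M\subset\C^3$ be given by
$$u=|z_1|^2,\qquad v=\frac{|z_2|^2+\Re(z_1\ov z_2^2)}{1-|z_1|^2}.$$
Here $\mathcal A=0$, $\theta_1=0$ and $\theta_2=\pi/2$. Each of the two equations defines a hypersurface of Levi rank one. By the uniqueness in Theorem \ref{T2}, these hypersurfaces are $S_+$ and $S_-$. The second is the 2-nondegenerate hypersurface of Gaussier-Merker [GM]. It has no non-zero tangent holomorphic vector field of type $(1,0)$. So there are no holomorphic coordinates in which the disks of this face lie in parallel lines.

\medskip
\noindent{\it Example 5.2}: Let $M$ be given by $u=|z_1|^2+\lambda(z_1^2+\ov z_1^2)$ and $v=|z_2|^2$, with $\lambda>\frac12$. All hypotheses of Theorem \ref{T1} hold except the ellipticity of the $z_1$-direction. Let $K=M\cap\ov{B(r)}$. We show that $\widehat K$ meets $\{v=|z_2|^2\}$ only in $K$, so that the corresponding face is absent.

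Let $P\in\widehat K$ satisfy $z_2(P)=t$ and $v(P)=|t|^2$. The affine function $v-2\Re(\ov tz_2)+|t|^2$ vanishes at $P$ and equals $|z_2-t|^2$ on $K$. So a representing measure for $P$ is carried by $K\cap\{z_2=t\}$. On this set $v$ is constant. Applying the measure to $(w-w(P))^2$, we see that it is carried by $K\cap\{z_2=t,\ w=w(P)\}$. This is a compact subset of a hyperbola, or of two lines, in a complex line. It is polynomially convex, and hence $P\in K$.

\section{Proof of Theorem \ref{T3}}

\subsection{Construction of the faces}

Put
$$Q=|x|^2-1,\qquad\varphi_0=\lambda_1(1-u^2)+\sum_{j\ge2}(\lambda_j-\lambda_1)|z_j|^2 .$$
This is a model pair, and $\varphi_0=\sum\lambda_j|z_j|^2$ on $\p\B$. Since $\lambda_1\le0$, the function $\varphi_0-v$ is plurisubharmonic. A direct computation gives
$$m(y)=-\prod_{j\ge2}(\lambda_j-\lambda_1)\cdot\Big(\frac14+\lambda_1^2u^2-\frac{\lambda_1}2\sum_{j\ge2}(\lambda_j-\lambda_1)|z_j|^2\Big),$$
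which has no real zero. So the graph of $\varphi_0$ has positive semi-definite Levi form of rank $n-1$.

Take $R$ from (B3), and put $\Lambda=\sqrt R$. Take $\eta$ and $\Omega$ from (B2), and shrink $\Omega$ so that it is connected and $|m|$ is bounded below on it. For $t>1$, let $\mathcal E_t$ be the Banach space of sequences $\e=(P_d)_{d\ge0}$ of real polynomials, with $\deg P_d\le d$ and
$$\|\e\|_t=\sum_d t^d\sup_\B|P_d|<\infty .$$
For $\e\in\mathcal E_\Lambda$, the function $h_\e=\varphi_0+\sum P_d$ is bounded and holomorphic on $\Omega$, by (B2). So Proposition \ref{disks} applies, with $Q_\e=Q$ and parameter space $\mathcal E_\Lambda$, at every $y_0$ with $|y_0|<1$. We regard a polynomial of degree at most $d$ as the sequence having it as $d$-th entry and zero elsewhere.

\begin{lemma}\label{degree}
Let $P_{d_1},\dots,P_{d_k}$ be real polynomials of degrees at most $d_1,\dots,d_k$, and put $D=\sum d_i$. Then $m^{5k}\Psi_k(P_{d_1},\dots,P_{d_k})$ is a polynomial of degree at most $D+12k$, independent of $y_0$. On $\p\B$ we have $\Psi_1(P_d)=P_d$, and $\Psi_k(P_{d_1},\dots,P_{d_k})=0$ for $k\ge2$.
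\end{lemma}

\pf{Lemma \ref{degree}} Let $\mathcal R(l,d)$ be the space of quotients $P/m^l$ with $\deg P\le d+2l$. Since $\deg m\le2$, these spaces increase with $l$ and $d$. Under multiplication the indices add. Differentiation maps $\mathcal R(l,d)$ into $\mathcal R(l+1,d)$, and division by $m$ maps it into $\mathcal R(l+1,d-2)$. As $m$ depends only on $y$, Lemma \ref{fischer} shows that for $a\in\mathcal R(l,d)$ the equation $\chi_{1\ov1}=a$ has a solution in $\mathcal R(l,d+2)$ that vanishes on $\p\B$. By the maximum principle, it is the only solution on each disk $E_y$ with zero boundary values.

We prove by induction on $k$ that
$$\Psi_k(P_{d_1},\dots,P_{d_k})\in\mathcal R(5k-5,\ D+2k-2).$$
By (\ref{lin}), $\Psi_1(P_d)$ is harmonic in $z_1$, and it equals $P_d$ on $\p\B$. So the case $k=1$ follows from Lemma \ref{fischer} and the maximum principle.

For $k\ge2$, take $\e=\sum t_iP_{d_i}$ and collect the coefficient of $t_1\cdots t_k$ in $J(\psi_\e)=0$ and in the boundary condition. We find that $\Psi_k$ vanishes on $\p\B$ and that $m(\Psi_k)_{1\ov1}$ is a sum of products. Each product consists of a polynomial of degree at most two and $j\ge2$ derivatives, of order at most two, of forms $\Psi_{k_1},\dots,\Psi_{k_j}$. The arguments of these forms partition $P_{d_1},\dots,P_{d_k}$. By induction, such a product lies in
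$$\mathcal R(5k-3j,\ D+2k-2j+2)\subset\mathcal R(5k-6,\ D+2k-2).$$
Dividing by $m$ and solving for $\Psi_k$ completes the induction. The recursion does not involve $y_0$, and the lemma follows. \epf

Finitely many of the neighborhoods $\omega$ in Proposition \ref{disks} cover $(1-\eta)\ov\B$. By (\ref{cauchy}), on this ball we have
$$|\Psi_k(P_{d_1},\dots,P_{d_k})|\le C^k\prod_i\Lambda^{d_i}\sup_\B|P_{d_i}| .$$
Apply (B2) to the polynomial in Lemma \ref{degree}, and then divide by $m^{5k}$. Since $\Lambda^2=R$, we obtain
$$\sup_\Omega|\Psi_k(P_{d_1},\dots,P_{d_k})|\le C_1^k\prod_iR^{d_i}\sup_\B|P_{d_i}| .$$

Given $h$, write $h=\sum P_d$ as in (B3). Then $\e=(P_d)$ satisfies $\|\e\|_R\le C\delta$. For small $\delta$, the series
$$\varphi_-=\varphi_0+\sum_{k\ge1}\ \sum_{d_1,\dots,d_k}\Psi_k(P_{d_1},\dots,P_{d_k})$$
converges uniformly on $\Omega$, and $|\varphi_--\varphi_0|=O(\delta)$ there. By Lemma \ref{degree}, $\varphi_-=\sum\lambda_j|z_j|^2+h$ on $\p\B$. On an open set $\varphi_-$ agrees with the function $\psi_\e$ of Proposition \ref{disks}. So $J(\varphi_-)=0$ identically.

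By the Cauchy estimates, $\varphi_-$ is $C^4$-close to $\varphi_0$ on a fixed ball slightly larger than $\B$. Hence its graph has positive semi-definite Levi form of rank $n-1$. Over the larger ball, its Levi leaves are $C^2$-close to pieces of lines parallel to the $z_1$-axis. On each leaf $|x|^2$ is thus a strictly convex function of $z_1$. So the part of a leaf over $\ov\B$ is empty, or one point of $M_h$, or a disk attached to $M_h$.

The same construction, after the change $w\mapsto-w$, gives $\varphi_+$. It is close to
$$\lambda_n(1-u^2)-\sum_{j<n}(\lambda_n-\lambda_j)|z_j|^2,$$
and $v-\varphi_+$ has positive semi-definite Levi form of rank $n-1$ along its graph. The difference $\varphi_+-\varphi_-$ vanishes on $\p\B$ and is $C^1$-close to $(\lambda_n-\lambda_1)(1-|x|^2)$. Its quotient by $1-|x|^2$ is therefore real analytic and positive.

\subsection{Identification of the hull}

Put $W=\{x\in\ov\B,\ \varphi_-\le v\le\varphi_+\}$. By convexity $\widehat{M_h}$ lies over $\ov\B$. Lemma \ref{upper}, applied to both faces, then gives $\widehat{M_h}\subset W$.

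Conversely, every point of $W\setminus M_h$ lies on a germ of a complex curve contained in $W$. For a holomorphic polynomial $P$ and $t>0$, the strictly plurisubharmonic function $|P|^2+t(|z|^2+|w|^2)$ therefore attains its maximum over $W$ on $M_h$. Letting $t\to0$, we get $W\subset\widehat{M_h}$. This completes the proof of Theorem \ref{T3}. \epf

\bigskip
\centerline{\bf REFERENCES}
\medskip
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

[BRT]: M. S. Baouendi, L. P. Rothschild and J.-M. Tr\'epreau, On the geometry of analytic discs attached to real manifolds, {\it J. Differential Geom.} 39, 379--405, 1994.

[Bed]: E. Bedford, Stability of envelopes of holomorphy and the degenerate Monge-Amp\`ere equation, {\it Math. Ann.} 259, 1--28, 1982.

[BG]: E. Bedford and B. Gaveau, Envelopes of holomorphy of certain 2-spheres in $\C^2$, {\it Amer. J. Math.} 105, 975--1009, 1983.

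[BK]: E. Bedford and W. Klingenberg, On the envelope of holomorphy of a 2-sphere in $\C^2$, {\it J. Amer. Math. Soc.} 4, 623--646, 1991.

[Bis]: E. Bishop, Differentiable manifolds in complex Euclidean space, {\it Duke Math. J.} 32, 1--21, 1965.

[Bur]: V. Burcea, On a family of analytic discs attached to a real submanifold $M\subset\C^{N+1}$, {\it Methods Appl. Anal.} 20, 69--78, 2013.

[DTZ1]: P. Dolbeault, G. Tomassini and D. Zaitsev, On Levi-flat hypersurfaces with prescribed boundary, {\it Pure Appl. Math. Q.} 6, 725--753, 2010.

[DTZ2]: P. Dolbeault, G. Tomassini and D. Zaitsev, Boundary problem for Levi flat graphs, {\it Indiana Univ. Math. J.} 60, 161--170, 2011.

[Do]: S. K. Donaldson, Holomorphic discs and the complex Monge-Amp\`ere equation, {\it J. Symplectic Geom.} 1, 171--196, 2002.

[FH]: H. Fang and X. Huang, Flattening a non-degenerate CR singular point of real codimension two, {\it Geom. Funct. Anal.} 28, 289--333, 2018.

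[FHYZ]: H. Fang, X. Huang, W. Yin and Z. Zhou, Bounding smooth Levi-flat hypersurfaces in a Stein manifold, arXiv:2409.08470.

[Fr]: M. Freeman, Local complex foliation of real submanifolds, {\it Math. Ann.} 209, 1--30, 1974.

[GM]: H. Gaussier and J. Merker, A new example of a uniformly Levi degenerate hypersurface in $\C^3$, {\it Ark. Mat.} 41, 85--94, 2003.

[GS]: X. Gong and L. Stolovitch, A survey on normal forms of real submanifolds with CR singularity, arXiv:2605.13157.

[Hu]: X. Huang, On an $n$-manifold in $\C^n$ near an elliptic complex tangent, {\it J. Amer. Math. Soc.} 11, 669--692, 1998.

[HK]: X. Huang and S. Krantz, On a problem of Moser, {\it Duke Math. J.} 78, 213--228, 1995.

[HY1]: X. Huang and W. Yin, Flattening of CR singular points and analyticity of the local hull of holomorphy I, {\it Math. Ann.} 365, 381--399, 2016.

[HY2]: X. Huang and W. Yin, Flattening of CR singular points and analyticity of the local hull of holomorphy II, {\it Adv. Math.} 308, 1009--1073, 2017.

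[KW]: C. Kenig and S. Webster, The local hull of holomorphy of a surface in the space of two complex variables, {\it Invent. Math.} 67, 1--21, 1982.

[KS]: D. Khavinson and H. S. Shapiro, Dirichlet's problem when the data is an entire function, {\it Bull. London Math. Soc.} 24, 456--468, 1992.

[Kl]: M. Klimek, {\it Pluripotential Theory}, Oxford University Press, 1991.

[LNR]: J. Lebl, A. Noell and S. Ravisankar, On the Levi-flat Plateau problem, arXiv:1809.01276.

[Le]: L. Lempert, La m\'etrique de Kobayashi et la repr\'esentation des domaines sur la boule, {\it Bull. Soc. Math. France} 109, 427--474, 1981.

[MW]: J. Moser and S. Webster, Normal forms for real surfaces in $\C^2$ near complex tangents and hyperbolic surface transformations, {\it Acta Math.} 150, 255--296, 1983.

[Si]: J. Siciak, On some extremal functions and their applications in the theory of analytic functions of several complex variables, {\it Trans. Amer. Math. Soc.} 105, 322--357, 1962.

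[ST]: Z. S\l odkowski and G. Tomassini, The Levi equation in higher dimensions and relationships to the envelope of holomorphy, {\it Amer. J. Math.} 116, 479--499, 1994.

[Tu]: A. Tumanov, Extension of CR functions into a wedge from a manifold of finite type, {\it Mat. Sb.} 136, 128--139, 1988.

[We]: S. Webster, On the reflection principle in several complex variables, {\it Proc. Amer. Math. Soc.} 71, 26--28, 1978.
}

\end{document}
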